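\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\C}{{\mathbf C}}
\newcommand{\Af}{{\mathbb A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\g}{{\mathfrak g}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Rationality of moduli spaces of unordered points in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the moduli space of $m$ unordered points in the complex
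projective plane is a rational variety for every $m\ge 6000$. The same
follows for $m$ points in $\P^{m-4}$. The resolution of the ideal of the
points is used to present the moduli space as a twisted Grassmann bundle
over a quotient of a space of Kronecker modules. We give a numerical
criterion for such a bundle to be rational, and verify it case by case.
\end{abstract}
\maketitle

\section{Introduction}
Eight general points in $\P^2$ lie on a pencil of cubics, which has a ninth
base point $p$. Conversely, a general pencil of cubics through $p$ has eight
further base points. Thus $\Sym^8\P^2$ is birational to a bundle of
Grassmannians $\Gr(2,9)$ over the plane, compatibly with the action of
$PGL_3$. Questions about eight points up to projective equivalence thereby
become questions about a linear representation of the stabilizer of $p$.

Now let
\[ Q(n,m)=(\Sym^m\P^n)/PGL_{n+1} \]
be the moduli space of $m$ unordered points in $\P^n$, regarded up to
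birational equivalence. The moduli space of ordered points is rational,
since $n+2$ of them can be used as a frame. So is $\Sym^m\P^n$, by a theorem
of Mattuck \cite{Mattuck}. Neither construction respects the other group
action, and it is a classical problem to decide whether $Q(n,m)$ is rational;
see \cite{DO} and \cite[\S 2.2.4]{Boehning} for background.

For $n=1$ this is the rationality problem for binary forms, solved by Katsylo
and Bogomolov \cite{Katsylo,BK}. For $n=2$, a few small values such as $m=5$
and $m=7$ have been treated by special constructions. The \emph{stable}
rationality of $Q(2,m)$ can be deduced from Koll\'ar's results on symmetric
powers of Severi--Brauer varieties \cite{Kollar}. I know of no earlier proof
that $Q(2,m)$ is rational for infinitely many $m$.

\subsection{A summary of results}
We settle the planar problem for all but finitely many $m$.

\begin{Theorem}\label{main}
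The variety $Q(2,m)$ is rational for every $m\ge 6000$.
\end{Theorem}

Association of point sets (see \cite[Ch.~III]{DO}) identifies $Q(2,m)$
birationally with $Q(m-4,m)$, which gives the following.

\begin{Corollary}
The moduli space of $n+4$ unordered points in $\P^n$ is rational for every
$n\ge 5996$.
\end{Corollary}

No attempt has been made to optimize the bound, and the remaining values of
$m$ are not settled here.

The role of the ninth point is played by a Kronecker module, extracted from
the resolution of $m$ general points found by Huizenga and
Coskun--Huizenga--Woolf \cite{Huizenga,CHW}. The sets of points with a given
Kronecker module are parametrized birationally by a Grassmannian $\Gr(k,n)$
(\S\ref{sec.res}). Our main tool is a rationality criterion for such
fibrations (\S\ref{sec.crit}). It requires enough room in the fibres, and a
base on which $PGL_3$ acts generically freely (\S\ref{sec.free}). Each
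requirement fails for infinitely many $m$, and in those cases we construct a
different fibration (\S\S\ref{sec.pos}--\ref{sec.zero}).

Several techniques are borrowed. The no-name lemma and the double bundle
method are those of \cite{BK}. The use of weights to keep track of Brauer
classes, and the idea of lowering a dimension vector by passing to a quotient
module, come from King and Schofield \cite{KS,Schofield}.

\section{Preliminaries}
The base field is $\C$. If $G$ acts on an irreducible variety $W$, then $W/G$
denotes any variety with function field $\C(W)^G$. We write $\approx$ for
birational equivalence.

\subsection{Weights}
Let $Z$ be a central diagonalizable subgroup of a linear algebraic group $G$,
acting trivially on $W$. We call $W$ \emph{free} if a general point has
trivial stabilizer in $G/Z$. A \emph{bundle} on $W$ is a $G$-linearized vector
bundle on a dense invariant open subset. It has \emph{weight} $\chi$ if $Z$
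acts on its fibres by the character $\chi$. Characters are written additively.
We denote by $\Gr(k,H)$ the bundle of $k$-dimensional subspaces of $H$, and put
$\P(H)=\Gr(1,H)$.

Suppose that $W$ is free. An open subset of $W$ is then a principal
$G/Z$-bundle, so bundles of weight zero descend to $W/G$. If $H\ne0$ has weight
$\chi$, then $\End H$ descends to a central simple algebra over $\C(W)^G$, and
$H'\mapsto\Hom(H,H')$ identifies the bundles of weight $\chi$ with its modules.
Hence a bundle is determined generically by its weight and rank. The ranks
which occur in weight $\chi$ are exactly the multiples of one integer
$e(\chi)$.

\begin{Lemma}\label{noname}
Let $H$ be a bundle on $W$ of weight $\chi$ and rank $n$.
\begin{enumerate}
\item[(a)] If $W$ is free and $\chi=0$, then $H/G\approx W/G\times\Af^n$. The
same holds for an equivariant affine bundle modelled on $H$.
\item[(b)] If $H'$ is a quotient of $H$ of rank $n'\ge k$, and $\Gr(k,H')$ is
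free, then
\[ \Gr(k,H)/G\approx \Gr(k,H')/G\times\Af^{k(n-n')}. \]
When $W$ is free, this applies to every $H'$ of weight $\chi$ with
$k\le n'\le n$.
\item[(c)] If $W$ is free and $e(\chi)\mid k$, then
$\Gr(k,H)/G\approx W/G\times\Af^{k(n-k)}$.
\item[(d)] If $W$ is free, then $\P(H)/G\approx\P(H^*)/G$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Part (a) is the no-name lemma, and follows by descent. In (b), an open subset
of $\Gr(k,H)$ is an affine bundle over $\Gr(k,H')$. It is modelled on the
bundle of maps from the tautological subbundle to $\ker(H\to H')$, which has
weight zero. Part (c) is the case $n'=k$. For (d), choose an invariant section
of $\End H$ with distinct eigenvalues, and send a general vector to the
covector which takes the value $1$ on each of its eigencomponents.
\end{proof}

\subsection{Kronecker modules}
Let $A=\C^3$ and $\Gamma=SL(A)$. Let $N$ be a $\Gamma$-module of dimension
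$\nu\ge3$, without trivial summands, on which the centre acts by a character.
For vector spaces $X,Y$ of dimensions $x,y$, put
\begin{gather*}
V=V(N;x,y)=\Hom(X,N\otimes Y),\qquad G=\Gamma\times GL(X)\times GL(Y),\\
\Phi=\Phi(x,y)=\nu xy-x^2-y^2 .
\end{gather*}
Elements $M\in V$ are called Kronecker modules. We always assume $\Phi>0$. By
a theorem of Kac \cite{Kac}, a general $M$ then has only scalar endomorphisms.

Let $Z\simeq\mu_3\times\C^*$ be the group of triples of scalars in $G$ which
act trivially on $V$. The stabilizer of a general $M$ in $G/Z$ embeds into
$PGL(A)$. The characters of $Z$ are generated by the weights
$\chi_A,\chi_X,\chi_Y$ of $A,X,Y$, and $\chi_X=\chi_Y+\chi_N$. Define the
\emph{degree} of a weight by $\deg\chi_X=\deg\chi_Y=1$ and $\deg\chi_A=0$. The
weights of degree zero are $0,\pm\chi_A$.

We use two standard operations. \emph{Transposition} replaces $(X,Y)$ by
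$(Y^*,X^*)$, and changes the sign of the degree. \emph{Castling} replaces a
general $M$ by $Y'\to N^*\otimes X$, where $Y'=\ker(N^*\otimes X\to Y)$. Open
subsets of $V(N;x,y)$ and $V(N^*;\nu x-y,x)$ are principal bundles over the
same Grassmannian, so castling preserves quotients, stabilizers, bundles and
weights. Both operations preserve $\Phi$ and $\gcd(x,y)$. Without increasing
$\max(x,y)$, they allow us to make the pair \emph{reduced}, that is, to
arrange that $x\le y\le\nu x/2$.

For a reduced pair we have
\begin{equation}\label{box}
\Phi(a,b)\le\Phi(x,y)\qquad\text{for all real } 0\le a\le x,\ 0\le b\le y .
\end{equation}
Indeed, by homogeneity we may assume $a=x$ or $b=y$, and $\Phi$ increases along
these two edges. In particular $\Phi(x,y)\ge(\nu-2)x^2$.

\begin{Lemma}\label{step}
Let $B$ be an irreducible $PGL(A)$-variety, and $U$ a $\Gamma$-bundle on $B$ of
rank $i<y$ having a weight. Assume $\Phi(x,y-i)>0$, and let $Y',G'$ correspond
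to the pair $(x,y-i)$. Then
\[ \P(U^*\otimes Y)/G\approx\P(H_1)/G',\qquad
H_1=U\otimes\coker(Y'^*\to X^*\otimes N), \]
where the bundles are taken on $B\times V(N;x,y)$ and $B\times V(N;x,y-i)$
respectively. The rank of $H_1$ is $i(\nu x-y+i)$, and its weight is opposite
to that of $U^*\otimes Y$.
\end{Lemma}
\begin{proof}
A general point of $\P(U^*\otimes Y)$ over $(b,M)$ is an inclusion
$U_b\subset Y$, given up to a scalar. Put $Y'=Y/U_b$. Then $M$ consists of a
map $M':X\to N\otimes Y'$ and a map $X\to N\otimes U_b$. The latter is well
defined up to a scalar and modulo the image of $\Hom(Y',U_b)$, so it gives a
point of $\P(H_1)$ over $(b,M')$. This is a bijection on general orbits.
\end{proof}

\section{General stabilizers}\label{sec.free}
The following is a dimension count in the manner of \cite{AVE}.

\begin{Proposition}\label{free}
If $\Phi\ge24$, then $V(N;x,y)$ is free.
\end{Proposition}
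\begin{proof}
We may assume that the pair is reduced. Suppose that $V$ is not free. The
stabilizer of a general point then contains a nontrivial element which is
unipotent or of finite order. Such elements form countably many conjugacy
classes. Hence there is $g\in G$, unipotent or of finite order, and noncentral
in $\Gamma$, such that $G\cdot V^g$ is dense. The codimension of $V^g$ is then
at most the dimension of the conjugacy class of $g$.

There is a probability measure $\pi$ on a compact subgroup of $G$ such that
$\dim W^g=\int\tr_W\,d\pi$ for every $G$-module $W$. If $g$ has finite order,
take the uniform measure on $\langle g\rangle$. If $g$ is unipotent, it lies in
the image of a homomorphism $SL_2\to G$, and we take
$(1+\cos\theta)\,d\theta/2\pi$ on the diagonal circle. Put $a=|\tr_X|$ and
$b=|\tr_Y|$. Conjugacy classes in $\Gamma$ have dimension at most $6$, so
\[ \nu xy-\int|\tr_N|\,ab\,d\pi\ \le\ 6+x^2+y^2-\int(a^2+b^2)\,d\pi . \]
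By \eqref{box} we have
$|\tr_N|ab-a^2-b^2\le\nu^{-1}|\tr_N|\,\Phi(x,y)$. The Cauchy--Schwarz
inequality now gives
\begin{equation}\label{cs}
\Phi\le6+\nu^{-1}\Phi\,\sqrt{\dim(\End N)^g}.
\end{equation}

We claim that every eigenspace of $g$ on $N$ has dimension at most $2\nu/3$.
If $g$ is semisimple, choose a root which is nontrivial on $g$, and decompose
$N$ into strings under the corresponding $SL_2$. An eigenvalue occurs at most
$\lceil l/2\rceil$ times in a string of length $l$. By the branching rule, a
nontrivial irreducible $\Gamma$-module has exactly one string of length one,
and at least one of length two. The claim follows. If $g$ is unipotent, it
specializes to a root element, whose fixed space contains one line from each
string, and the same count applies.

Now $\dim(\End N)^g$ is a sum of squares of numbers which add up to $\nu$ and
are at most $2\nu/3$. These are the multiplicities of the eigenvalues, or the
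parts of the transposed Jordan partition. Thus $\dim(\End N)^g\le5\nu^2/9$, and
\eqref{cs} gives $\Phi\le6/(1-\sqrt5/3)<24$.
\end{proof}

\begin{Lemma}\label{grassfree}
Let $H$ be a bundle on $V$ of rank $n$ having a weight. Suppose that, for
general $M$, no nontrivial element of the stabilizer of $M$ in $G/Z$ acts
trivially on $\P(H_M)$. If $k$ and $n-k$ exceed $8$, then $\Gr(k,H)$ is free.
\end{Lemma}
\begin{proof}
The traceless part of a nonscalar operator specializes, by conjugation and
scaling, to a nilpotent operator of rank one. An invariant subspace of the
latter lies in its kernel or contains its image. By semicontinuity, the fixed
locus of a nonscalar operator on $\Gr(k,n)$ therefore has codimension at least
$\min(k,n-k)$. The stabilizer of $M$ has dimension at most $8$, so the fixed
loci of its nontrivial elements do not fill a dense set.
\end{proof}

\section{A criterion for rationality}\label{sec.crit}

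\begin{Proposition}\label{crit}
Let $H$ be a bundle of rank $n$ on $V=V(N;x,y)$, whose weight has degree
$\pm1$. Let $0\le k\le n$, with $\gcd(x,y,k)=1$. Put
\[ h=\gcd(x,y),\qquad t=\max(x,y),\qquad \sigma=k\cdot\max(0,\,n-k-3h). \]
Then $\Gr(k,H)/G\times\Af^s$ is rational in each of the following cases:
\begin{enumerate}
\item[(i)] $V$ is free and $s+\sigma\ge3t+18$;
\item[(ii)] $\Gr(k,H)$ is free, $s\ge18$ and $\sigma\ge3t$.
\end{enumerate}
\end{Proposition}
If $k=0$, then $H$ plays no role and the assertion concerns $V/G\times\Af^s$.

\begin{proof}
We may assume that $(x,y)$ is reduced.

\smallskip\noindent\emph{Step 1: an auxiliary variety.}
Let $\Lambda$ be the group generated by $x\chi_X$, $y\chi_Y$ and $k\chi_H$.
Taking determinants of $X$, $Y$ and the tautological subbundle, we see that
every element of $\Lambda$ is the weight of a line bundle on $\Gr(k,H)$. The
same holds on $\Gr(k,H')$ for any $H'$ of weight $\chi_H$. Since
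$\gcd(x,y,k)=1$, there is $\chi_0\in\Lambda$ of degree one.

We choose a variety $B$, with a bundle $U_\tau$ of each weight $\tau$ of degree
zero, as follows.
\begin{itemize}
\item If $\chi_A\in\Lambda$, let $B=\P(A^{\oplus3})$, and let $U_\tau$ be a
power of the tautological line bundle.
\item Otherwise $\Lambda=\mathbf Z\chi_0$. Let $B=(\End A)^2$, and let $U_\tau$
be $\C$, $A$ or $A^*$.
\end{itemize}
In both cases $PGL(A)$ acts generically freely on $B$, so $B\times V$ is free.
The quotient $B/\Gamma$ is rational: it is a point in the first case, and in
the second this is Formanek's theorem \cite{Formanek}. Moreover, if $\Gr(k,H')$
is free, then Lemma \ref{noname}(c) or (a) gives
\begin{equation}\label{buy}
(B\times\Gr(k,H'))/G\approx\Gr(k,H')/G\times\Af^{\dim B},\qquad \dim B\le18 .
\end{equation}
Finally, we have
\begin{equation}\label{div}
\rank U_{\chi_X-\chi_0}\mid x,\qquad \rank U_{\chi_Y-\chi_0}\mid y,\qquad
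\rank U_{\chi_H\mp\chi_0}\mid k,
\end{equation}
where the sign is chosen to give degree zero. This is clear in the first case.
In the second, $x(\chi_X-\chi_0)$ is an element of $\Lambda$ of degree zero,
hence vanishes. So $3\mid x$ unless $\chi_X=\chi_0$, and likewise for $y$ and
$k$.

\smallskip\noindent\emph{Step 2: reduction to a projective bundle.}
Any weight $\chi$ of degree $\pm1$ is obtained by tensoring $X^{\pm1}$, or
$Y^{\pm1}$, with one of $\C,A,A^*$ (here $X^{-1}=X^*$). Hence $e(\chi)\mid3h$
on $B\times V$, and also on $V$ if $V$ is free. By Lemma \ref{noname}(b), we
may replace $H$ by a bundle $H'$ of the same weight and the least possible rank
$n'\ge k$. This splits off an affine space of dimension $k(n-n')\ge\sigma$. In
case (i) we do this over $V$ and then apply \eqref{buy}. In case (ii) we apply
\eqref{buy} first, and then do it over $B\times V$. Either way, our variety
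becomes
\[ \Gr(k,H')/G\times\Af^{s_1},\qquad s_1\ge3t, \]
with $H'$ now a bundle on $B\times V$.

Let $H_0$ be a bundle on $B\times V$ of weight $\chi_0$ and rank $e\le3h\le3t$.
Consider the fibre product of $\P(H_0)$ and $\Gr(k,H')$. On $\Gr(k,H')$ there
is a line bundle of weight $\chi_0$. On $\P(H_0)$ there is one too, so by
\eqref{div} there is a bundle of weight $\chi_H$ whose rank divides $k$.
Applying Lemma \ref{noname}(c) to both projections, we obtain
\[ \Gr(k,H')/G\times\Af^{e-1}\approx\P(H_0)/G\times\Af^{k(n'-k)}. \]
Thus our variety is birational to $\P(H_0)/G\times\Af^{s_2}$, with
$e+s_2\ge3t$.

\smallskip\noindent\emph{Step 3: induction.}
Consider varieties $\P(H_0)/G\times\Af^{s_2}$, where $H_0$ is a nonzero bundle
of weight $\pm\chi_0$ on $B\times V(N;x,y)$, and put $b=\rank H_0+s_2$. By
Lemma \ref{noname}(b),(d), the birational type depends only on $(x,y)$ and $b$.
We shall lower $x$ or $y$ repeatedly, keeping the birational type and the first
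two conditions in \eqref{div}. The sum $b+\Phi(x,y)$ is constant, by
dimensions. Since the initial pair was reduced, \eqref{box} shows that
$b\ge3t$ throughout.

At each stage, transpose if necessary so that $x\le y$. Let
$U=U_{\chi_Y-\chi_0}$, of rank $i\mid y$. The bundle $U^*\otimes Y$ has weight
$\chi_0$ and rank $iy\le3t\le b$, so we may take it as $H_0$.

If $y\ge2i$, then $1/2\le(y-i)/x<y/x$, and so $\Phi(x,y-i)>0$. Lemma \ref{step}
replaces $(x,y)$ by $(x,y-i)$.

If $y=i$, a general point of $\P(U^*\otimes Y)$ identifies $Y$ with $U$ up to a
scalar. Then $\P(H_0)/G\approx\Gr(x,N\otimes U)/\Gamma$, the Grassmann bundle
being taken over $B$. The weight of $N\otimes U$ is $\chi_X-\chi_0$. By
\eqref{div} and Lemma \ref{noname}(c), this quotient is birational to the
product of $B/\Gamma$ and an affine space. It is therefore rational.
\end{proof}

\section{The resolution of general points}\label{sec.res}

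\subsection{Triads}
We recall some facts from \cite{Drezet,GR}; see also \cite[\S2]{Huizenga}.
Exceptional bundles on $\P^2$ are $\Gamma$-equivariant. A \emph{triad}
$(F,E_1,E_2)$ is a full strong exceptional collection of three such bundles.
Their ranks $\rho,r_1,r_2$ form a Markov triple, and so belong to
$\{1,2,5,13,29,34,89,\dots\}$. The three \emph{arrow spaces}
\[ U_1=\Hom(F,E_1),\qquad N=\Hom(E_1,E_2),\qquad U_2=\Hom(E_2,F(3)) \]
are said to be opposite to $E_2,F,E_1$, and have dimensions $3r_2,3\rho,3r_1$.
With $U_0=\Hom(F,E_2)$, composition gives an exact sequence
\begin{equation}\label{mut}
0\to U_2^*\to U_1\otimes N\to U_0\to0 .
\end{equation}
The mutation which discards $E_1$ produces a triad whose arrow spaces are
$U_1^*,N^*,U_0$, the last being opposite to the new bundle. Up to the rotation
$(F,E_1,E_2)\mapsto(E_1,E_2,F(3))$, every triad is reached from a triad of line
bundles by mutations in which the new rank is at least twice the product of the
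two ranks retained.

For a $\Gamma$-module $W$, let $\ell(W)$ be the maximum of $a+b$ over the
highest weights $(a,b)$ of its summands. By Weyl's formula,
\begin{equation}\label{weyl}
\text{every irreducible summand of $W$ has dimension at most }(\ell(W)/2+1)^3 .
\end{equation}

\begin{Lemma}\label{arrows}
Suppose that $F$ has the largest rank in the triad, and let $\nu=3\rho$. The
centre of $\Gamma$ acts on $N$ by a nontrivial character. For $\rho=1,2,5$, the
module $N$ is, up to duality,
\[ A,\qquad \Sym^2A,\qquad \ker(\Sym^2A\otimes A^*\to A) \]
respectively. For $\rho\ge13$ we have $N=N'\oplus N''$ with
$\nu/4\le\dim N''<\nu/2$.
\end{Lemma}
\begin{proof}
The first two assertions follow from \eqref{mut} by induction on mutations.
Under a mutation, the value of $\ell$ on the new arrow space is at most the sum
of its values on the other two. The same induction therefore gives
$2^{\ell}\le2\rho$, where $\ell=\ell(N)$. It also gives $\ell\le4$ for
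$\rho=13$, and $\ell\le5$ for $\rho=29,34$.

Let $D$ be the largest dimension of an irreducible summand of $N$. By
\eqref{weyl}, $D\le27$ if $\nu=39$, and $D\le42$ if $\nu=87$ or $102$. If
$\rho\ge89$, then either $\ell\le6$ and $D\le64$, or $\ell\ge7$ and
$D<\frac34\,2^\ell\le\nu/2$. So in all cases $D\le3\nu/4$ and $D\ne\nu/2$. If
$D\ge\nu/4$, take for $N''$ that summand or its complement. Otherwise, add up
irreducible summands until the dimension first reaches $\nu/4$.
\end{proof}

\subsection{A model for $Q(2,m)$}
We quote the following from \cite{Huizenga} and \cite[\S\S5--6]{CHW}.

\begin{Theorem}[Huizenga, Coskun--Huizenga--Woolf]\label{chw}
Let $m\ge2$. There are a triad $(F,E_1,E_2)$ in which $F$ has the largest rank,
and integers $x,y>0$, $k\ge0$, with the following properties. The ideal sheaf
of $m$ general points has a two-term resolution whose differential is, or is
dual to, a map
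\begin{equation}\label{res}
F^k\oplus E_1^x\longrightarrow E_2^y .
\end{equation}
The moduli space of semistable Kronecker modules $E_1^x\to E_2^y$ has positive
dimension; that is, $\Phi(x,y)>0$ for $\nu=3\rho$.
\end{Theorem}

In the notation of \cite{CHW}, the triad is
$(E_{-\gamma-3},E_{-\alpha-3},E_{-\beta})$, or
$(E_\gamma,E_\beta,E_{\alpha+3})$ in the dual case, where $\gamma=\alpha.\beta$
is the corresponding exceptional slope. For $\rho=1$ this is Gaeta's
Hilbert--Burch resolution. Comparing ranks gives
\begin{equation}\label{rk}
r_2y-r_1x-\rho k=\pm1,\qquad\text{hence}\qquad\gcd(x,y,k)=1 .
\end{equation}
On $V=V(N;x,y)$ define the bundle
\[ H=\coker(U_1\otimes X\to U_0\otimes Y), \]
whose weight has degree one. Let $n$ be its rank.

\begin{Proposition}\label{model}
We have $Q(2,m)\approx\Gr(k,H)/G$, and
\begin{equation}\label{dim}
2m=\Phi+1+k(n-k).
\end{equation}
If $k>0$, then $n=(9\rho r_2-3r_1)y-3r_2x$.
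\end{Proposition}
\begin{proof}
By openness, a general map \eqref{res} resolves the ideal sheaf of a general
set of $m$ points. There are no nonzero $\Hom$ or $\Ext^1$ groups from the
target of the resolution to its source. So isomorphisms of ideal sheaves
correspond bijectively to isomorphisms of resolutions.

Write the source of \eqref{res} as $F\otimes K\oplus E_1\otimes X$. The map
consists of some $M\in V$ and an element of $\Hom(K,U_0\otimes Y)$. The
automorphism group of the source is
\[ (GL(K)\times GL(X))\ltimes\Hom(K,U_1\otimes X). \]
Dividing by the unipotent factor leaves $M$ and a map $K\to H_M$. An ideal
sheaf has only scalar automorphisms. Hence for $k>0$ both $K\to H_M$ and
$U_1\otimes X\to U_0\otimes Y$ are injective. It follows that
$\Sym^m\P^2\approx\Gr(k,H)/(GL(X)\times GL(Y))$, equivariantly for $\Gamma$,
and all the assertions follow.
\end{proof}

For seven and eight points, this separation of the Hilbert--Burch matrix into a
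linear part and a residual linear space appears in
\cite[\S3]{Chipalkatti}; see also \cite{BB}.

From now on assume $m\ge6000$. We keep the notation $h,t,\sigma$ of Proposition
\ref{crit}.

\section{The case $k>0$}\label{sec.pos}
We first record that
\begin{equation}\label{big}
y\ge55\ \text{ if }\rho=1,\qquad y\ge40\ \text{ if }\rho=2\text{ and }\Phi\le23 .
\end{equation}
For $\rho=1$ we have $k=y-x\pm1$ and $n=6y-3x$. Substitution in \eqref{dim}
gives $2m\le4y(y+1)$. For $\rho=2$ we have $2k=y-x\pm1$ and $n=15y-3x$, so
$2m\le24+15y^2/2$.

If $\rho\ge5$, then $V$ is free. Indeed, $\Phi\ge24$ unless $\nu=15$ and the
reduced pair is $(1,1)$. In that case $\P(N)=\P H^0(T_{\P^2}(1))$ parametrizes
birationally the sets of seven points (see \cite{BB}), and seven general points
have trivial stabilizer. The three subsections below therefore cover all cases
with $k>0$.

\subsection{$\rho\ge5$, or $\rho=2$ and $\Phi\ge24$}
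Here $V$ is free, and $r_1,r_2\le\rho/2$. From \eqref{rk} we get $x\le r_2y$
and $k\le y/2$. Hence $t\le r_2y$, and
\[ n\ge(9\rho r_2-3r_1-3r_2^2)\,y\ge6\rho r_2y . \]
Since $h\le y$, it follows that
\[ \sigma-3t\ \ge\ n-\tfrac72y-3r_2y\ \ge\ (6\rho-\tfrac{13}2)\,r_2y . \]
This is at least $18$ unless $\rho=2$ and $y\le3$, which \eqref{dim} excludes.
So Proposition \ref{crit}(i) applies with $s=0$.

\subsection{$\rho=1$ and $\Phi\ge24$}\label{lines}
Again $V$ is free, and $x\le y$. If $k\ge2$, then $h$ divides $y-x=k\mp1$, so
$h\le k+1$. Also $n\ge3y+3(k-1)$ and $k\le y$. Thus $n-k-3h\ge2y-6$, and
$\sigma\ge4y-12\ge3y+18$, as required.

If $k=1$, then $x=y$ or $x=y-2$. Choose $U=A$ or $A^*$ so that $U^*\otimes Y$
has the weight of $H$. Since $n\ge3y$, Lemmas \ref{noname}(b) and \ref{step}
give
\[ Q(2,m)\approx\P(H_1)/G'\times\Af^{n-3y}, \]
where $H_1$ is a bundle of rank at least $6y-9$ on $V(N;x,y-3)$. This space is
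free, and $\gcd(x,y-3)\le3$. The new value of $\sigma$ is at least
$6y-19\ge3y+18$, so Proposition \ref{crit}(i) applies.

\subsection{$\rho\le2$ and $\Phi\le23$}
Now $V$ need not be free. We shall find a proper quotient $H'$ of $H$ such that
$\Gr(k,H')$ is free.

We have $x\le y$. Apply the castling $(x,y)\mapsto(\nu x-y,x)$ as long as
$y\ge(\nu-1)x$. After $j$ steps we reach spaces $X_0,Y_0$ of dimensions
$x_0\le y_0<(\nu-1)x_0$. In this range $\Phi\ge(\nu-2)x_0^2$. Hence $x_0\le4$,
$y_0\le7$ if $\nu=3$, and $x_0\le2$, $y_0\le9$ if $\nu=6$.

Put $N_i=N$ for odd $i$ and $N_i=N^*$ for even $i$. Define $\Gamma$-modules by
\[ \Pi_{-1}=U_1,\qquad\Pi_0=U_0,\qquad
\Pi_{i+1}=\coker(\Pi_{i-1}\to\Pi_i\otimes N_i), \]
where the map is adjoint to the projection $\Pi_{i-1}\otimes N_{i-1}\to\Pi_i$.
Substituting $Y=(N^*\otimes X)/Y'$ into the definition of $H$, and repeating,
we find
\[ H=\coker(\Pi_{j-1}\otimes X_0\to\Pi_j\otimes Y_0). \]
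Let $D$ be the largest dimension of an irreducible summand of $\Pi_j$.

\begin{Lemma}\label{est}
We have $j\ge1$, $k\ge18$ and $n-k-Dy_0\ge37$.
\end{Lemma}
\begin{proof}
Let $\nu=3$. If $j\le2$, then $y\le8y_0-3x_0\le44$, contrary to \eqref{big}. So
$j\ge3$, $x\le y/2$, and $y/y_0$ is at least $13,34,89,\dots$ for
$j=3,4,5,\dots$. Since $\ell(\Pi_j)\le j+2$, \eqref{weyl} gives
$Dy_0\le(j/2+2)^3y_0\le3.3\,y$. On the other hand, $n-k\ge4y-1$ and
$k\ge y/2-1$. Now use $y\ge55$.

Let $\nu=6$. Then $j\ge1$ by \eqref{big}, so $x\le y/5$ and $y\ge5^jy_0$. Since
$\ell(\Pi_j)\le2j+3$, we get $Dy_0\le(j+5/2)^3y_0\le8.6\,y$, whereas
$n-k\ge13.9\,y$. If $k\le17$, then $y\le43$, and \eqref{dim} gives
$2m\le24+17\cdot645<12000$, which is false.
\end{proof}

The modules $U_1$ and $N$ are irreducible. By induction, $\Pi_i$ has exactly
one irreducible summand $T_i$ with maximal $\ell$, namely the Cartan product of
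$U_1,N_{-1},\dots,N_{i-1}$. Multiplication induces the Cartan product
$T_{i-1}\otimes N_{i-1}\to T_i$.

Since $n>Dy_0$, there is an irreducible summand $\Pi''\ne T_j$ of $\Pi_j$ such
that the image $H''$ of $\Pi''\otimes Y_0$ in $H$ is nonzero. Put $H'=H/H''$.
By Lemma \ref{est}, its rank $n'$ satisfies $n'-k\ge37$.

\begin{Lemma}
The variety $\Gr(k,H')$ is free.
\end{Lemma}
\begin{proof}
Let $\mathbb F$ be the flag variety of $\Gamma$. Write $T_j=H^0(\mathbb F,L)$
and $N_{j-1}=H^0(\mathbb F,L')$. As $j\ge1$, both $N$ and $N^*$ contribute to
the highest weight of $T_j$. This weight is therefore regular, and $L$ is very
ample. A general module $M:X_0\to N_{j-1}\otimes Y_0$ defines a sheaf
\[ \cC=\coker(X_0\otimes L\otimes L'^{-1}\to Y_0\otimes L). \]
Since $x_0\le y_0$, the support of $\cC$ contains a divisor. The map
\[ \Pi_j\otimes Y_0\to T_j\otimes Y_0\to H^0(\cC) \]
factors through $H'_M$.

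Let $g$ stabilize $M$ and act on $H'_M$ as a scalar. For $p$ in the support of
$\cC$, the maps from $H'_M$ to the fibres of $\cC$ at $p$ and $gp$ then have
the same kernel. If $gp\ne p$, choose $f\in T_j$ vanishing at $p$ but not at
$gp$. Then $f\otimes Y_0$ maps to zero in the first fibre and onto the second,
a contradiction. So $g$ fixes a divisor in $\mathbb F$ pointwise. But the fixed
locus of a nontrivial element of $PGL(A)$ on $\mathbb F$ has dimension at most
one. Hence $g\in Z$, and Lemma \ref{grassfree} applies.
\end{proof}

Lemma \ref{noname}(b) now gives $Q(2,m)\approx\Gr(k,H')/G\times\Af^s$, with
$s\ge k\ge18$. For the pair $(x_0,y_0)$ we have $h\le4$ and $t\le9$, so
$\sigma\ge25k\ge3t$. Proposition \ref{crit}(ii) completes the case $k>0$.

\section{The case $k=0$}\label{sec.zero}
Here $Q(2,m)\approx V/G$, with $\gcd(x,y)=1$ and $\Phi=2m-1$. There is no
Grassmannian fibre, so we must produce a fibration in some other way.

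\subsection{$\rho\ge13$}
Assume that $(x,y)$ is reduced. Since $\nu^2x^2/4\ge\Phi\ge11999$, we have
$\nu x\ge219$. Write $N=N'\oplus N''$ as in Lemma \ref{arrows}, and let
$\nu'\ge(\nu+1)/2$ be the dimension of $N'$. The expression $\nu'xy-x^2-y^2$ is
concave in $y$. Evaluating it at $y=x$ and at $y=\nu x/2$ shows that
\[ \nu'xy-x^2-y^2\ \ge\ (\nu/4-1)x^2\ \ge\ (\tfrac14-\tfrac1{39})\,\nu x\ >\ 24 . \]
So $V'=V(N';x,y)$ is free. By Lemma \ref{noname}(a),
$V/G\approx V'/G\times\Af^s$ with $s\ge\nu xy/4$. Finally,
\[ s-3y\ge(\tfrac14-\tfrac1{13})\,\nu xy>18, \]
and Proposition \ref{crit}(i) applies.

\subsection{$\rho=1$ or $2$}
After transposing, and replacing $A$ by $A^*$ if necessary, we may assume that
$x=y+1$ and that $N=A$ or $\Sym^2A$. Then $2m=y(y+1)$ and $y\ge110$ in the
first case, while $2m=4y(y+1)$ and $y\ge55$ in the second.

Put $(U,U')=(A,\wedge^2A)$ or $(A^*,A)$ respectively. The natural product
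$U\otimes N\to U'$ associates to $M$ a map
\[ \varphi_M:U\otimes X\to U'\otimes Y . \]
For $N=A$ this is the map used by Strassen \cite{Strassen}. Let $R$ be the
$\Gamma$-equivariant Kronecker module $R_X\to N\otimes R_Y$, where
\[ R_X=U^*,\qquad R_Y=(U^*\otimes N^*)/U'^* . \]
Thus $\dim R_Y=6$ or $15$, and $\Hom(R,M)=\ker\varphi_M$.

\begin{Lemma}\label{flat}
For general $M$, the space $K=\Hom(R,M)$ has dimension three, and
$R\otimes K\to M$ is injective.
\end{Lemma}
\begin{proof}
In each size at least two there is a square module $M_0:X_0\to N\otimes Y_0$
with $\varphi_{M_0}$ invertible. For $N=\Sym^2A$, take a nondegenerate conic
times the identity matrix. For $N=A$, take three matrices $(I,C,C')$ with
$[C,C']$ invertible. For example, $C$ may be diagonal with distinct entries and
$C'$ a cyclic permutation matrix.

Extend $M_0$ to $\C v\oplus X_0$ by sending $v$ to some $w\in N\otimes Y_0$. The
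resulting $\varphi_M$ is surjective, with kernel
\[ K=\{u\otimes v-\psi(u):u\in U\},\qquad \psi(u)=\varphi_{M_0}^{-1}(u\cdot w). \]
Regard $\psi$ as an element of $\End U\otimes X_0$. The map $R_X\otimes K\to X$
is injective if and only if the components of $\psi$, together with the
identity, span $\End U$.

Consider the span of the identity and of these components, as $(M_0,w)$ runs
over all pairs of size two. It is $\Gamma$-stable. If it consisted of scalars,
every $w$ would lie in $M_0(X_0)$, which is absurd. So it equals $\End U$, and
eight pairs suffice to span it. Taking their direct sum with one more block of
size $y-16$, we obtain an $M$ with $\varphi_M$ surjective and
$R_X\otimes K\to X$ injective.

Now fix this $K$, and vary $M$ in the linear space defined by
$K\subseteq\ker\varphi_M$. The induced map $R_Y\otimes K\to Y$ is then
arbitrary. It is injective in general, because $y\ge3\dim R_Y$. All the
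required conditions are open on the locus where $\varphi_M$ is surjective.
\end{proof}

The lemma implies that $\End R=\C$. It also shows that a general $M$ is
canonically an extension of a module $M'$ by $R\otimes K$, where $M'$ has
dimensions
\[ (x',y')=(y-8,\,y-18)\quad\text{or}\quad(y-8,\,y-45). \]
All extensions of this shape form an irreducible family, whose general member
has $\dim\Hom(R,M)=3$ by semicontinuity. Such an extension is determined up to
isomorphism by $M'$ and a three-dimensional subspace of $\Ext^1(M',R)$. Hence
\[ V/G\approx\Gr(3,H_1)/G', \]
where $H_1$ is the bundle on $V(N;x',y')$ with fibres
\[ \Ext^1(M',R)=\coker\bigl(\Hom(X',R_X)\oplus\Hom(Y',R_Y)\to
\Hom(X',N\otimes R_Y)\bigr). \]
Its weight has degree $-1$. The numerical data are as follows.
\[ \begin{array}{c|c|c|c}
N&\Phi(x',y')&\rank H_1\text{ is at least}&\gcd(x',y')\text{ divides}\\ \hline
A&y^2-26y+44&9y-12&10\\
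\Sym^2A&4y^2-212y+71&72y-21&37
\end{array} \]
In both cases $\Phi(x',y')\ge24$ and $\gcd(x',y',3)=1$. Also
$\sigma\ge3(\rank H_1-114)\ge3x'+18$. So Proposition \ref{crit}(i) applies.

\subsection{$\rho=5$}
Now $\{r_1,r_2\}=\{1,2\}$. After transposing we may assume $(x,y)=(p,2p\pm1)$.
Then $2m=25p^2\pm11p$, so $p\ge22$. We may also take $N$ to be the space of
tensors $\sum q_j\otimes e_j^*$ in $\Sym^2A\otimes A^*$ with
$\sum\partial_jq_j=0$. Here $e_1,e_2,e_3$ is a basis of $A$, and
$\partial_j=\partial/\partial e_j$. Differentiation gives a product
$A^*\otimes N\to\g$, where $\g=\mathfrak{sl}(A)$.

Regard a general $M$ as a subspace $Y^*\subset N\otimes X^*$. Consider the map
\[ \alpha:A^*\otimes Y^*\to\g\otimes X^*, \]
and let $K\subset\g^*\otimes X$ be the annihilator of its image. Any subspace
$K\subset\g^*\otimes X$ defines a map
\[ \beta_K:N\otimes X^*\to A\otimes K^*, \]
and in our situation $Y^*\subseteq\ker\beta_K$. Call $M$ \emph{good} if $\alpha$
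is injective and $\beta_K$ is surjective. This is an open condition, and it is
preserved by direct sums.

\begin{Lemma}
For $p\ge9$ there are good modules of dimensions $(p,2p\pm1)$.
\end{Lemma}
\begin{proof}
First let $(x,y)=(1,2)$. Let $Y^*$ be spanned by
\[ e_1^2\otimes e_1^*-e_1e_2\otimes e_2^*-e_1e_3\otimes e_3^*,\qquad
e_2^2\otimes e_2^*-e_1e_2\otimes e_1^*-e_2e_3\otimes e_3^* . \]
The image of $\alpha$ is spanned by the traceless diagonal matrices and
$E_{12},E_{13},E_{21},E_{23}$, where $E_{ij}=e_i\otimes e_j^*$. So $\alpha$ is
injective. The map $\beta_K$ records the six numbers $\partial_i\partial_3q_j$
for $j=1,2$. These are arbitrary, since any $q_1,q_2$ can be completed to an
element of $N$. Thus this module is good, and direct sums give good modules of
dimensions $(p,2p)$.

To obtain $(p,2p+1)$, adjoin to $Y^*$ a vector $v$ such that
$\beta_K(v):A^*\to K^*$ is injective. Then $\alpha$ remains injective, and $K$
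is replaced by a subspace, so the new module is good.

To obtain $(p,2p-1)$, replace $Y^*$ by the kernel of a nonzero functional
$\eta$. Certainly $\alpha$ remains injective. The derivatives of any
$v\in\ker\beta_K$ lie in the image of $\alpha$, which gives an injective map
\[ \delta:\ker\beta_K\to\End A\otimes Y^*,\qquad
\delta(v)=1\otimes v\ \text{ for }v\in Y^* . \]
The new $K^*$ is an extension of the old one by $A^*$. The new $\beta$ is
therefore surjective if and only if $(1\otimes\eta)\delta$ maps onto $\End A$.

Consider the span of the images of these maps, over all good modules of
dimensions $(1,2)$ and all $\eta$. It is $\Gamma$-stable and contains the
identity. It does not consist of scalars, because $\ker\beta_K$ has dimension
$9>2$. So it equals $\End A$, and nine pairs $(M,\eta)$ suffice to span it. Take
their direct sum, and add $p-9$ further good blocks.
\end{proof}

Put $\kappa=8p-3y=2p\mp3$. Consider the pairs $(K,Y^*)$ such that
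$\dim K=\kappa$, the map $\beta_K$ is surjective, and $Y^*$ is a
$y$-dimensional subspace of $\ker\beta_K$. They form a Grassmann bundle over an
open subset of $\Gr(\kappa,\g^*\otimes X)$. The open subset where $\alpha$ is
injective is nonempty by the lemma, and it is the variety of good subspaces
$Y^*$. Hence
\[ V/G\approx\Gr(y,H_1)/G', \]
where $H_1=\ker\beta_K$ is a bundle on $V(\g^*;\kappa,p)$, of rank $9(y-p)$,
whose weight has degree $-1$.

Here $8\kappa p-\kappa^2-p^2\ge24$, $\gcd(\kappa,p)\le3$ and $\gcd(p,y)=1$.
Moreover,
\[ \sigma\ge(2p-1)(7p-17)\ge3(2p+3)+18 . \]
Proposition \ref{crit}(i) applies once more, and Theorem \ref{main} is proved.
\qed

\section{Open problems}
It is natural to expect that $Q(2,m)$ is rational for every $m$. Proposition
\ref{crit} can be tested for any given $m$, and it often applies below our
bound. For instance, if $m=d(d+3)/2$, then Gaeta's resolution has
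$(x,y,k)=(d,d,1)$. In \S\ref{lines} one then has $\rank H_1=6d+9$, and the
argument proves rationality for all $d\ge8$. The values with $k=0$ and
$\rho\le2$ seem to be the hardest, since the module $M'$ of \S\ref{sec.zero}
may have $\Phi<0$, or may not exist. One example is $m=28$.

Our method says nothing about $Q(n,m)$ when $3\le n\le m-5$. It depends on the
fact that the resolution of a set of planar points is a general element of a
vector space, and I know of no substitute for this in higher codimension.

\end{document}
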